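\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{cInd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\gap}{gap}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
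\newcommand{\cW}{\mathcal W}
\newcommand{\reg}{\mathrm{reg}}

\title{The Local Langlands Correspondence for $GL(n,F)$ and\\
Harish-Chandra's Character Formula on Wildly Ramified Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $F$ be a $p$-adic field, $E/F$ an extension of degree $n$, and $\chi$ a
sufficiently regular character of $E^*$. We show that the representation of
$GL(n,F)$ with Langlands parameter $\Ind_{W_E}^{W_F}\chi$ has a character of
Harish-Chandra's type on any prescribed compact set of regular elements, and
that a compact piece of this formula determines it. The representation is
compactly induced from $\chi$ and a Weil representation, with no correcting
twist. Nothing is assumed about $p$, $n$ or $E/F$: the extension may be wildly
ramified and need not be Galois. For $n$ prime, including $n=p$, this describes
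the correspondence for all but finitely many supercuspidal representations up
to twist. The proof evaluates Rankin--Selberg gamma factors by stationary
phase, and removes the remaining root of unity by global class field theory.
\end{abstract}

\section{Introduction}

In this paper we describe the local Langlands correspondence for $GL(n,F)$,
where $F$ is a finite extension of $\mathbb Q_p$, on parameters induced from
sufficiently regular characters of an arbitrary extension $E/F$ of degree $n$.
The answer is a character formula like the one Harish-Chandra found for real
groups. It holds for wildly ramified and non-Galois extensions, and for $p=2$.

We first recall the tame case. Howe \cite{Howe} attached a supercuspidal
representation to an admissible character $\chi$ of a tame extension $E/F$. Its
parameter is induced from a twist of $\chi$ by a character of finite order
\cite{Moy,BHtame}. For $n$ prime, Adrian \cite{Adrian} observed that the twist
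disappears when the representation is specified by a Weyl character formula on
a double cover of $E^*$. This point of view has since been developed for
general tame groups by Kaletha \cite{Kal} and Fintzen--Kaletha \cite{FK}; see
\cite{Tam,OT} for the comparison with the correspondence for $GL(n)$, and
\cite{GLT} for the Weyl denominator when $p=2$. Henniart \cite{Hen92} and
Chan--Oi \cite{CO} showed in many tame cases that such a formula determines the
representation.

Adrian asked whether this picture survives wild ramification. There the
correspondence exists \cite{HT,Hen00}, but much less is known about what it
does. Bushnell and Henniart \cite{BHeff} reduce its description to totally wild
representations, and relate the ramification on the two sides \cite{BHram}.
Explicit descriptions are available in special families, such as $GL(2)$
\cite{Kutzko}, cyclic extensions of degree $p$ \cite{Moeglin}, and epipelagic
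representations \cite{BHepi}. If $E/F$ is cyclic, induction of parameters is
characterized by a character identity \cite{HH}. If $E/F$ is not Galois, then
$E^*$ is in general not an endoscopic group, and no such identity is available.
One can pass to the Galois closure by cyclic base change, but this loses a
twist at each step; an unramified twist of $p$-power order is the typical
residue (compare \cite{BHwild}).

Let us explain what replaces the Weyl denominator. Let $G=GL_F(E)$ and $T=E^*$.
A character $\chi$ of $T$ has a differential $X$, which makes
$V=\operatorname{Lie}G/\operatorname{Lie}T$ a symplectic space on which $T$
acts. The metaplectic group of $V$ then gives a double cover of $T$. For a
compact torus in a real group, the character of the Weil representation on this
cover is, up to a constant, the reciprocal of the Weyl denominator. Over $F$ it
is given by a Weil index, and this makes sense however ramified $T$ is.

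\begin{definition}
Let $E$ be an \'etale $F$-algebra of degree $n$, let $\psi$ be a nontrivial
character of $F$, and let $\chi$ be a unitary character of $E^*$. A
\emph{differential} of $\chi$ is an $X\in E$ with $\chi(\exp z)=\psi(\tr Xz)$
for $z\in p^2\mathfrak o_E$. If $x_1,\dots,x_n\in\overline F$ are its
conjugates, put $\gap(X)=\min_{i\ne j}|x_i-x_j|$. For regular $\tau\in E^*$
define a quadratic form on $V$ by
\[
q_{X,\tau}(y)=\tfrac12\tr\big([X,y][y,\tau]\big).
\]
For regular semisimple $g\in G$ put
\[
\cF(\chi)(g)=|D(g)|^{-1/2}\sum_{\tau\in E^*,\ \tau\sim g}
\chi(\tau)\,\gamma_\psi(q_{X,\tau}).
\]
Here $D$ is the Weyl discriminant, $\gamma_\psi$ is the Weil index, and the sum
is over the conjugates of $g$ that lie in $E^*$.
\end{definition}

The differential is well defined up to a bounded error, which does not affect
$\cF(\chi)$ once $\gap(X)$ is large. By (\ref{signs}) below, for $n=2$ the
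function $\cF(\chi)$ has the form of Adrian's formula. We write
$\Ind\chi$ for the $n$-dimensional representation of $W_F$ induced from $\chi$,
and $\pi(\varphi)$ for the representation with parameter $\varphi$. Our main
results are the following.

\begin{theorem}\label{main1}
Let $E$ be any \'etale $F$-algebra of degree $n$, and let $\Omega$ be a compact
set of regular semisimple elements of $G$. There is a constant $C$ such that,
whenever $\gap(X)\ge C$, the character of $\pi(\Ind\chi)$ equals $\cF(\chi)$ on
$\Omega$.
\end{theorem}

\begin{theorem}\label{main2}
Let $E$ be a field, and let $\Omega$ be a compact open set of regular elements
of $E^*$ which generates $E^*$. There is a constant $C$ such that, whenever
$\gap(X)\ge C$, exactly one irreducible representation of $G$ has character
$\cF(\chi)$ on $\Omega$. It is the supercuspidal representation
$\cInd\sigma_\chi$ of Section \ref{existence}, and its Langlands parameter is
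$\Ind\chi$.
\end{theorem}

\begin{corollary}\label{main3}
Let $n$ be prime, with $n=p$ allowed. Up to twisting by characters of $F^*$,
all but finitely many supercuspidal representations of $GL(n,F)$ are among
those described by Theorem \ref{main2}.
\end{corollary}

We comment on the hypotheses. The condition on $\gap(X)$ is the analogue of a
sufficiently regular infinitesimal character; the differences $|x_i-x_j|$ may
have very different sizes. We do not compute $C$, and we work on a fixed
compact set $\Omega$. Thus the theorems do not contain the tame results above
in small depth, and they say nothing about parameters that are not induced from
a character. Characteristic zero is used for the exponential map, and because
$F$ has only finitely many extensions of each degree.

The construction of a representation with character $\cF(\chi)$ adapts methods
of Howe \cite{Howe,HoweK}, Adler \cite{Adler} and Duflo \cite{Duflo}. The Weil
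representation over $F$ is used in a related way in \cite{FK}. The main point
of the paper is to find the parameter of this representation. We compute its
gamma factors against other representations of the same kind, using localized
Whittaker functions in the spirit of Pa\v{s}k\=unas--Stevens \cite{PS} and
Nelson--Venkatesh \cite{NV}. It follows that the parameter is $\Ind(\chi\delta)$
for a character $\delta$ whose values are Weil indices of quadratic forms
defined over $\mathbb Q$. We never evaluate these forms. Weil's product formula
shows that $\delta$ is a local component of a Hecke character, and that Hecke
character is trivial at every prime of degree one.

Section 2 fixes notation, and Section 3 recalls what we use about the
correspondence. In Section 4 we construct a representation with character
$\cF(\chi)$ and show that it is unique. In Section 5 we compute gamma factors
of pairs. In Section 6 we identify the parameter and prove the main results.
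Three auxiliary lemmas are collected in the Appendix.

\section{Notation and Definitions}

The absolute value of $F$ is extended to $\overline F$. Characters of
multiplicative groups are unitary unless we say otherwise. We write $a\doteq b$
if $a$ is a positive real multiple of $b$. For a quadratic form $q$ over $F$,
possibly degenerate, $\gamma_\psi(q)$ is the eighth root of unity with
$\gamma_\psi(q)\doteq\int_L\psi(q(y))\,dy$ for all large lattices $L$
\cite{Weil}.

Let $\g=\operatorname{End}_F(E)$ and $\ft=E\subset\g$. Since
$E\otimes\overline F=\overline F{}^n$, an element $z\in\g$ has matrix entries
$z_{ij}$, and $\ft$ is diagonal. We identify $V=\g/\ft$ with the matrices having
zero diagonal, and write $z=z_\ft+z_V$. The symbol $\|\cdot\|$ denotes the
maximum of the absolute values of the coordinates. For $X\in\ft$ put
\[
\psi_X(z)=\psi(\tr Xz),\qquad
\langle z,z'\rangle=\tr X[z,z']=\sum_{i\neq j}(x_i-x_j)z_{ij}z'_{ji}.
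\]
For a lattice $\fj\subset\g$, let $\fj^*$ be its dual under $\psi\circ\tr$. For
a lattice $\Lambda\subset V$, let $\Lambda^\perp$ be its dual under
$\psi\circ\langle\ ,\ \rangle$. The character of $\pi$ is $\Theta_\pi$.

We argue throughout with sequences, and suppress the index. The word
\emph{fixed} means independent of the index. The symbols $O$, $o$, $\ll$,
$\asymp$ refer to the index, and every assertion is meant for all sufficiently
large indices. We pass to subsequences freely; in particular \'etale algebras
of a given degree may be assumed fixed. A sequence $\chi$ has differential $X$
if $\chi\circ\exp=\psi_X$ on some fixed lattice. So $X$ may be changed by
$O(1)$, and twisting $\chi$ by characters of bounded conductor does not change
it. Every sequence $X$ is a differential.

\begin{definition}
A sequence $(\chi,X)$ is \emph{regular} if $\gap(X)\to\infty$. A sequence of
irreducible representations $\pi$ \emph{has character $\cF(\chi)$} if
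$\Theta_\pi=\cF(\chi)$ on every fixed compact subset of $G^{\reg}$.
\end{definition}

Theorem \ref{main1} says that $\pi(\Ind\chi)$ has character $\cF(\chi)$ for
every regular sequence. It is enough to prove this along a subsequence of any
given sequence.

\section{What is known about the correspondence}

All local factors are taken at $s=\frac12$, with respect to $\psi$ and
self-dual measures. The correspondence \cite{HT,Hen00} matches irreducible
parameters with supercuspidal representations, and $\det\varphi$ with the
central character. For unitary parameters trivial on $SL(2)$, the
representation $\pi(\varphi)$ is generic, direct sums correspond to parabolic
induction, and
$\gamma(\pi(\varphi)\times\pi(\varphi'))=\gamma(\varphi\otimes\varphi')$.

Let $N\subset GL(n,F)$ be the upper unitriangular group and
$\psi_N(g)=\psi(\sum g_{i,i+1})$. Let $e=(0,\dots,0,1)$, and let $f_0$ be the
first standard column vector. Let $W,W'$ be $\psi_N$-Whittaker functions of
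irreducible unitary generic representations $\pi,\pi'$. For a Schwartz function
$\Phi$ on row vectors put $\widehat\Phi(f)=\int\Phi(e')\psi(e'f)\,de'$. After a
change of variable on the dual side, the functional equation
\cite[Theorem 2.7]{JPSS} reads
\begin{equation}\label{FE}
\int_{N\backslash G}W\overline{W'}(g)\,\widehat\Phi(g^{-1}f_0)\,|\det g|^{-1/2}dg
=\omega_{\pi'}(-1)^{n-1}\gamma(\pi\times\pi'^\vee)
\int_{N\backslash G}W\overline{W'}(g)\,\Phi(eg)\,|\det g|^{1/2}dg ,
\end{equation}
where $\omega_{\pi'}$ is the central character. We use it only when both
integrands are compactly supported modulo $N$. We also use the fact that a
Whittaker function of an irreducible representation is determined by its
restriction to the stabilizer of $e$ \cite{JS}.

For an \'etale algebra $A$, let $\lambda_{A/F}$ be the Langlands constant, so
that $\epsilon(\Ind\Theta)=\lambda_{A/F}\,\epsilon(\Theta)$ for characters
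$\Theta$ of $A^*$. It is a fourth root of unity, and is unchanged when $\psi$
is scaled by a square. It equals $1$ if $A$ and $\psi$ are unramified, and it
satisfies a product formula over number fields \cite{Deligne}.

\begin{lemma}\label{gauss}
Let $\Theta$ be a sequence of characters of $A^*$ with differential $Z$, and
suppose that all conjugates of $Z$ tend to infinity. Then
\[
\gamma(\Theta)=\epsilon(\Theta)
=\Theta(Z)^{-1}\,\psi(\tr Z)\,\gamma_\psi\big(y\mapsto\tfrac12\tr Zy^2\big).
\]
If $A$ is a field, and $\varphi_0$ is a sequence of semisimple $d$-dimensional
representations of $W_A$, trivial on a fixed open subgroup of inertia, then
$\gamma(\varphi_0\otimes\Theta)=\epsilon(\Theta)^d\det\varphi_0(Z)^{-1}$.
\end{lemma}

\begin{proof}
We may assume that $A$ is a field. Then $\epsilon(\Theta)$ is the phase of
$\int_{|a|=|Z|}\Theta(a)^{-1}\psi(\tr a)\,d^*a$. If $|y|\,|Z|^{1/2}$ is less
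than a small constant, replacing $a$ by $a\exp y$ multiplies the integrand by
$\psi(\tr(a-Z)y)$. So only $a=Z\exp y$ with $|y|\ll|Z|^{-1/2}$ contribute.
There the integrand is $\Theta(Z)^{-1}\psi(\tr Z+\frac12\tr Zy^2)$. The second
statement is Deligne's twisting formula \cite[4.16]{Deligne}. It is uniform in
$\varphi_0$ because, up to unramified twist, only finitely many irreducible
constituents occur.
\end{proof}

\section{Supercuspidal character formulas for $GL(n,F)$}

From now on $n\ge2$, the case $n=1$ being trivial.

\subsection{Setup}

Let $X\in\ft$ be arbitrary. For $i\ne j$ put
$w_{ij}=\max(1,|x_i-x_j|)^{1/2}$, and let $t_X$ be the smallest of these
numbers. For $1\le t\le t_X$ put $w_{ii}=t$ and
\[
|z|_t=\max_{i,j}\,w_{ij}|z_{ij}|.
\]
The ultrametric inequality gives $w_{ik}\le\max(w_{ij},w_{jk})\le
w_{ij}w_{jk}/t$. Hence
\begin{equation}\label{norms}
|zz'|_t\le t^{-1}|z|_t|z'|_t,\qquad |\langle z,z'\rangle|\le|z|_t|z'|_t .
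\end{equation}
The term of degree $d$ in the Campbell--Hausdorff series is $p^{1-d}$ times a
$\mathbb Z_p$-combination of Lie monomials \cite[II.8]{Bourbaki}. So if
$|z|_t,|z'|_t\le c$ and $c/t$ is small, then
\begin{equation}\label{BCH}
\log(\exp z\exp z')=z+z'+z'',\qquad |z''|_t\ll c^2/t,\qquad
\tr Xz''=\tfrac12\langle z,z'\rangle+O(c^3/t).
\end{equation}
Moreover $z''$ is a Lipschitz function of $(z,z')$ with constant $O(c/t)$. These
implied constants depend only on $F$.

Let $\fj(c,t)=\{z\in\g:|z|_t\le c\}$. If $c/t$ is small, then
$J(c,t)=\exp\fj(c,t)$ is a compact open subgroup, and $\exp$ carries Haar
measure to Haar measure. If $\rho$ is small, then for every $t$ the formula
\[
\theta(\exp z)=\psi_X(z)
\]
defines a character of $J(\rho,t)$. Let $\Pi(\rho,t)$ be the projector onto its
eigenspace in a representation. The lattice $\Lambda(c)=\fj(c,t)\cap V$ does
not depend on $t$.

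The space $\g$ is an orthogonal sum of finitely many fixed subspaces, on each of
which $w_{ij}$ is constant. Therefore every $Z\in\fj(\rho,t)^*$ satisfies
$|Z_{ij}|\ll w_{ij}/\rho$. For the same reason, if $\gap(X)\ge1$, then
$\Lambda(\rho)^\perp$ lies between two lattices $\Lambda(c)$ with
$c\asymp1/\rho$.

Now let $(\chi,X)$ be a regular sequence. Let $(h,S)$ be the smooth Heisenberg
representation of $V$, so that
$h(y)h(y')=\psi(\frac12\langle y,y'\rangle)h(y+y')$. For $\Lambda=\Lambda(\rho)$
with $\rho$ small, let $p_\Lambda$ be the projector onto the space $S^\Lambda$
of $\Lambda$-fixed vectors. This space is irreducible under $\Lambda^\perp$.

\begin{lemma}\label{heis}
Fix a small $\rho$, then $c$ with $\Lambda(\rho)^\perp\subset\Lambda(c)$, and
then a large $t$. Let $\pi$ be a smooth representation, $H$ the
$\theta$-eigenspace of $J(\rho,t)$, and $\widetilde H$ the span of
$\pi(J(c,t))H$ over those $\exp z$ with $z_\ft\in\fj(\rho,t)$. There is a space
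$U$ such that
\[
\widetilde H=S^{\Lambda(c)^\perp}\otimes U,\qquad
H=S^{\Lambda(\rho)}\otimes U,
\]
and $\pi(\exp z)=\psi_X(z)\,h(z_V)\otimes1$ on $\widetilde H$ whenever
$z_V\in\Lambda(c)$ and $z_\ft\in\fj(\rho,t)$.
\end{lemma}

\begin{proof}
By (\ref{BCH}), for $z,z'\in\fj(c,t)$ we have $\exp z\exp z'=\exp(z+z')j$ with
$j\in J(\rho,t)$ and $\theta(j)=\psi(\frac12\langle z,z'\rangle)$. So the
operators $\psi_X(-z)\pi(\exp z)$ satisfy the Heisenberg relations on
$\widetilde H$. Those with $z\in\fj(\rho,t)$ are trivial on $H$. Those with
$z\in\ft\cap\fj(\rho,t)$ or $z\in\Lambda(c)^\perp$ are also central, hence
trivial on $\widetilde H$. Now apply the Stone--von Neumann theorem.
\end{proof}

\subsection{The factor $\gamma_\psi(q_{X,\tau})$}

In coordinates, $q_{X,\tau}(y)=\sum_{i<j}(x_i-x_j)(\tau_i-\tau_j)y_{ij}y_{ji}$.
Consider any form $\sum_{i<j}b_{ij}y_{ij}y_{ji}$ with $b_{ij}\neq0$ symmetric
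and Galois equivariant. It is an orthogonal sum over the Galois orbits of pairs
$\{i,j\}$. Let $F_{ij}$ and $F_{ij}^\pm$ be the fields of definition of the
ordered and the unordered pair. If they are equal, the summand is hyperbolic.
Otherwise we call the orbit \emph{symmetric}, and the summand is
$\tr(b_{ij}\Nm y_{ij})$ on $F_{ij}$. Its Weil index is
$\kappa_{ij}(b_{ij})g_{ij}$, where $\kappa_{ij}$ is the quadratic character of
$F_{ij}/F_{ij}^\pm$, and $g_{ij}=\gamma_\psi(\tr\circ\Nm)$ satisfies
$g_{ij}^2=\kappa_{ij}(-1)$. Since $(x_i-x_j)^2=-\Nm(x_i-x_j)$, we obtain
\begin{equation}\label{signs}
\gamma_\psi(q_{X,\tau})=\prod_{\text{symmetric orbits}}
g_{ij}^{-1}\,\kappa_{ij}(d_{ij}(\tau)),\qquad
d_{ij}(\tau)=\frac{\tau_i-\tau_j}{x_i-x_j}.
\end{equation}
For regular $\tau$ put
\[
\Theta_\omega(\tau)=|D(\tau)|^{-1/2}\gamma_\psi(q_{X,\tau}),\qquad
\beta_\tau(y)=\tfrac14\big\langle(\Ad\tau+1)(\Ad\tau-1)^{-1}y,\,y\big\rangle .
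\]
On a fixed compact subset of $T^{\reg}$, the function $\Theta_\omega$ is
invariant under a fixed open subgroup. The functionals $\mu_\ell$ and the
operators $I_{\ell',\ell}$ in the next lemma are recalled in Lemma
\ref{lagr}.

\begin{lemma}\label{weil}
There is a smooth representation $\omega$ of $T$ on $S$ such that
$\omega(\tau)h(y)\omega(\tau)^{-1}=h(\Ad(\tau)y)$ and, for regular $\tau$ and
the self-dual measure,
\[
\omega(\tau)=\Theta_\omega(\tau)\int_V\psi(\beta_\tau(y))\,h(y)\,dy .
\]
\begin{enumerate}
\item[(a)] If $\tau$ lies in a fixed compact subset of $T^{\reg}$ and $\rho$ is
small, then $\tr(\omega(\tau)p_{\Lambda(\rho)})=\Theta_\omega(\tau)$.
\item[(b)] For fixed $\rho$, a fixed open subgroup of $T$ acts trivially on
$S^{\Lambda(\rho)}$.
\item[(c)] For regular $\tau$ and any Lagrangian $\ell$,
$\ \mu_\ell\circ\omega(\tau)\doteq
\gamma_\psi(q_{X,\tau})\,\gamma_\psi(\beta_\tau|_\ell)\,
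I_{\Ad(\tau)^{-1}\ell,\,\ell}\,\mu_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integral is Howe's Gaussian \cite{HoweW,Thomas}; call it $A(\tau)$. On a
vector fixed by a small $\Lambda$, averaging over $\Lambda$ shows that only
$y\in(\Ad\tau-1)\Lambda^\perp$ contribute. A change of variable gives
$A(\tau)h(y)=h(\Ad(\tau)y)A(\tau)$. So if $\tau,\tau',\tau\tau'$ are regular,
$A(\tau)A(\tau')$ is a multiple of $A(\tau\tau')$. Comparing coefficients of
$h(0)$, the multiple is
\[
\int_V\psi(\beta_\tau+\beta_{\tau'})
=\gamma_\psi(\beta_\tau+\beta_{\tau'})
\left|\frac{D(\tau)D(\tau')}{D(\tau\tau')}\right|^{1/2}.
\]
The form $\beta_\tau+\beta_{\tau'}$ has coefficients
$b_{ij}=d_{ij}(\tau\tau')/(d_{ij}(\tau)d_{ij}(\tau'))$. By (\ref{signs}), the
multiple equals
$\Theta_\omega(\tau\tau')/(\Theta_\omega(\tau)\Theta_\omega(\tau'))$. Thus
$\omega$ is multiplicative on regular triples. As $T^{\reg}$ is open and dense,
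$\omega$ extends uniquely to a representation of $T$.

We have $\tr(h(y)p_\Lambda)=1_\Lambda(y)/\operatorname{vol}\Lambda$, and
$\psi\circ\beta_\tau=1$ on $\Lambda(\rho)$ for small $\rho$. This gives (a). For
(b), fix a regular $\tau$. On $S^{\Lambda(\rho)}$ the integral runs over a
bounded set, so $\omega(\tau\tau')=\omega(\tau)$ there for $\tau'$ in a fixed
neighbourhood of $1$.

Both sides of (c) are invariant under $\Ad(\tau)^{-1}\ell$, so they are
proportional. Realize $S$ on a complement of $\ell$, by the functions
$y\mapsto\mu_\ell(h(y)\xi)$. Then $I_{\Ad(\tau)^{-1}\ell,\ell}\,\mu_\ell$ is a
Haar measure on a subspace times $\psi$ of a quadratic form. Integrating first
over $\ell$ shows that $\mu_\ell\circ A(\tau)$ has the same shape, multiplied by
$\gamma_\psi(\beta_\tau|_\ell)$. Compare the two near the origin.
\end{proof}

\subsection{On certain decompositions in $G$}

The first lemma identifies the Fourier coefficients of a character along a
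torus. Here $X$ need not be regular.

\begin{lemma}\label{fourier}
Let $\Omega\subset T^{\reg}$ be compact, and let $\rho$ be small in terms of
$\Omega$. For all $X\in\ft$, $1\le t\le t_X$, $\tau\in\Omega$, and all
irreducible $\pi$, the trace of $\pi(\tau)\Pi(\rho,t)$ is the average of
$\Theta_\pi(\tau\exp z)\psi_X(-z)$ over $z\in\ft\cap\fj(\rho,t)$.
\end{lemma}

\begin{proof}
The trace is the average of $\Theta_\pi(\tau j)\theta(j)^{-1}$ over
$j\in J(\rho,t)$. The operator $B=\Ad(\tau)^{-1}-1$ on $V$ and its inverse are
bounded in terms of $\Omega$. For $z\in\ft\cap\fj(\rho,t)$ and
$y\in B^{-1}\Lambda(\rho)$ put
\[
j(z,y)=\exp(\Ad(\tau)^{-1}y)\exp(z)\exp(-y).
\]
By (\ref{BCH}), $\log j(z,y)-(z+By)$ has Lipschitz constant $O(\rho)$. So $j$ is
a bijection onto $J(\rho,t)$ which preserves normalized Haar measure. The
element $\tau j(z,y)$ is conjugate to $\tau\exp z$. The three factors of
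$j(z,y)$ lie in a group $J(\rho',t)$, with $\rho'\ll\rho$, on which $\theta$ is
a character. Hence $\theta(j(z,y))=\psi_X(z)$.
\end{proof}

Suppose that $(\chi,X)$ is regular, and that $\Theta_\pi=\cF(\chi)$ on a fixed
neighbourhood of $\Omega$ in $T$. For small $z\in\ft$, the function
$\cF(\chi)(\tau\exp z)$ is a combination of the characters $\psi_{\iota X}(z)$,
$\iota\in\operatorname{Aut}(E/F)$. These are distinct on any fixed lattice. So
for small fixed $\rho$ and fixed $t$,
\begin{equation}\label{trace}
\tr\big(\pi(\tau)\Pi(\rho,t)\big)=\chi(\tau)\Theta_\omega(\tau)\ne0
\qquad(\tau\in\Omega).
\end{equation}

Call a sequence of vectors or covectors \emph{balanced} if its coordinates are
nonzero and of comparable size. Let $e$ be a balanced covector, and let
$\cP=\{g:eg=e\}$, with Lie algebra $\fp$. There is a basis in which $X$ is a
companion matrix, with ones below the diagonal, and $e=(0,\dots,0,1)$. Let
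$N\subset\cP$ be the upper unitriangular group in this basis, $\fn$ its Lie
algebra, and $\fb$ the upper triangular matrices. Note that
$\psi_N(\exp y)=\psi_X(y)$ for $y\in\fn$.

\begin{lemma}\label{mirabolic}
Let $(\chi,X)$ be regular and let $t\to\infty$. Fix a small $\rho$. There is a
fixed $c$ with the following properties.
\begin{enumerate}
\item[(a)] The map $z\mapsto z_V$ is an isomorphism $\fp\to V$, and
$|z|_t\asymp|z_V|_t$ on $\fp$. The image $\ell$ of $\fn$ is Lagrangian.
\item[(b)] If $g\in\cP$ intertwines the character $\theta$ of $J(\rho,t)$, then
$g\in\exp(\fp\cap\fj(c,t))$.
\item[(c)] Let $v$ be a $\theta$-eigenvector of $J(\rho,t)$, and $\lambda$ a
$\psi_N$-Whittaker functional. If $g\in\cP$ and $\lambda(\pi(g)v)\ne0$, then
$g\in N\exp(\fp\cap\fj(c,t))$.
\end{enumerate}
By transposition, the same holds for the stabilizer of a balanced vector $f$,
with $N$ attached to the flag spanned by $f,Xf,X^2f,\dots$.
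\end{lemma}

\begin{proof}
If $ez=0$, then $\|z_\ft\|\ll\|z_V\|$ because $e$ is balanced. Also
$\langle\fn,\fn\rangle=0$. Counting dimensions gives (a).

By (a), $y\mapsto\tr([y,X]\,\cdot)$ is an isomorphism from $\fp$ to its dual,
bounded with bounded inverse. By (\ref{norms}),
\[
|\tr((\ad y)^dX\cdot y')|\le t^{1-d}\,|y|_t^d\,|y'|_t .
\]
So the terms of degree at least two in $\Ad(\exp y)X$ have Lipschitz constant
$o(1)$ on bounded sets. The annihilator $\fp^\perp$ of $\fp$ consists of the
matrices supported in the last column. By the contraction principle, for every
$Z\in\fj(\rho,t)^*$ there is a $y\in\fp$ with
\begin{equation}\label{normal}
|y|_t\ll1,\qquad X+Z\equiv\Ad(\exp y)X\pmod{\fp^\perp}.
\end{equation}

In (b), $\Ad(g)(X+Z)=X+Z'$ for some $Z,Z'\in\fj(\rho,t)^*$. By (\ref{normal}),
an element $g'=\exp(-y')\,g\exp(y)$ of $\cP$ fixes $X$ modulo $\fp^\perp$. Then
$\Ad(g')X$ is a companion matrix with the same characteristic polynomial as
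$X$, so it equals $X$. Thus $g'\in T\cap\cP=1$.

In (c), the characters $\psi_X$ and $\psi_{\Ad(g)X}$ agree on
$\fn\cap\Ad(g)\fj(\rho,t)$. Hence $\Ad(g)(X+Z)\in X+\fb$ for some
$Z\in\fj(\rho,t)^*$. Since $\fp^\perp\subset\fb$, (\ref{normal}) gives
$X':=\Ad(g')X\in X+\fb$ with $g'=g\exp y$. The rows $eX'^k=eX^kg'^{-1}$ are then
unitriangular combinations of the rows $eX^k$. So $g'\in N$.
\end{proof}

\subsection{On the existence of a representation with character $\cF(\chi)$}
\label{existence}

Let $E$ be a field and $(\chi,X)$ a regular sequence. Then $T$ preserves the
norms $|\cdot|_t$. Fix a small $\rho$ and then a large $t$. Put
\[
\Lambda=\Lambda(\rho),\qquad \fk=\ft\cap\fj(\rho,t),\qquad
J^+=\exp(\fk\oplus\Lambda^\perp).
\]
By (\ref{BCH}), $J^+$ is a group, and $\exp z\mapsto\psi_X(z)h(z_V)$ is an
irreducible representation of it on $S^\Lambda$. On $T\cap J^+=\exp\fk$ it
agrees with $\chi\omega$, by Lemma \ref{weil}(b). The two combine to a
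representation $\sigma_\chi$ of $TJ^+$, which is $\theta$-isotypic on
$J(\rho,t)$. Put $\pi_\chi=\cInd_{TJ^+}^G\sigma_\chi$.

\begin{proposition}\label{exist}
The representation $\pi_\chi$ is irreducible and supercuspidal, and the
$\theta$-eigenspace of $J(\rho,t_X)$ in it is $\sigma_\chi$. If
$\Omega\subset G^{\reg}$ is compact and $\rho$ is small in terms of $\Omega$,
then $\Theta_{\pi_\chi}=\cF(\chi)$ on $\Omega$.
\end{proposition}

\begin{proof}
Let $g$ intertwine the character $\theta$ of $J(\rho,t_X)$. We have $G=\cP T$,
where $\cP$ is the stabilizer of the trace. By Lemma \ref{mirabolic}(b), we may
assume $g=\exp y$ with $|y|_{t_X}\ll1$. For $y'\in\Lambda$, the element
$g\exp(y')g^{-1}$ lies in $J(\rho,t_X)$, and $\theta$ takes the value
$\psi\langle y,y'\rangle$ on it. So $y_V\in\Lambda^\perp$ and $g\in J^+$. The
first two assertions follow by Mackey theory \cite[11.4]{BHbook}.

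For the last one we may assume $\Omega\subset(E')^*$, for an \'etale algebra
$E'$ of degree $n$. Let $g\in\Omega$. Expand
$z\mapsto\Theta_{\pi_\chi}(g\exp z)$ in a Fourier series on a small fixed
lattice of $E'$, and suppose that $\psi_Y$ occurs. Apply Lemma \ref{fourier} to
$Y$, with $t=1$. It shows that $\pi_\chi$ contains the character $\theta$ of a
group $J(\rho',1)$ attached to $Y$, with $\rho'$ fixed. This character
intertwines with the character $\theta$ of $J(\rho,t)$ attached to $X$. So
$Y+Z'$ is conjugate to $X+Z$, for some $Z',Z$ in the two dual lattices.

By Lemma \ref{gersh}, the conjugates of $Y$ can be matched with those of $X$ up
to $O(1)$. Since $\gap(X)\to\infty$, the matching is Galois equivariant. Thus
$Y=\iota X+O(1)$ for an isomorphism $\iota:E\to E'$. So on a smaller fixed
lattice,
\[
\Theta_{\pi_\chi}(g\exp z)=\sum_\iota a_\iota\,\psi_{\iota X}(z).
\]
Put $\tau=\iota^{-1}(g)$. The elements $\iota X$ differ by at least $t_X^2$, so
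Lemma \ref{fourier} with $t=t_X$ isolates one term:
\[
a_\iota=\tr\big(\pi_\chi(\tau)\Pi(\rho,t_X)\big)=\tr\sigma_\chi(\tau)
=\chi(\tau)\Theta_\omega(\tau).
\]
The last equality is Lemma \ref{weil}(a). Now put $z=0$.
\end{proof}

Letting $\Omega$ grow slowly with the index, we obtain a sequence of unitary
supercuspidal representations which has character $\cF(\chi)$.

\subsection{On whether two representations share the same formula}

\begin{proposition}\label{unique}
Let $\Omega$ be as in Theorem \ref{main2}, and let $\rho$ be small in terms of
$\Omega$. If $\pi$ is irreducible and $\Theta_\pi=\cF(\chi)$ on $\Omega$, then
$\pi\cong\pi_\chi$.
\end{proposition}

\begin{proof}
By (\ref{trace}), the $\theta$-eigenspace of $J(\rho,t)$ in $\pi$ is nonzero. It
is a finite-dimensional representation of $TJ^+$. By Lemma \ref{heis}, its
restriction to $J^+$ is a multiple of $\sigma_\chi$. So it contains
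$\sigma_{\chi\nu}$ for some, possibly non-unitary, character $\nu$ of
$T/\exp\fk$. The proof of Proposition \ref{exist} shows that
$\pi\cong\cInd\sigma_{\chi\nu}$, and that the eigenspace equals
$\sigma_{\chi\nu}$. Then (\ref{trace}) gives $\nu=1$ on $\Omega$, so $\nu=1$.
\end{proof}

\section{Gamma factors of pairs}

\subsection{Localized vectors}

In this chapter $E$ is any \'etale algebra. We first recover the Weil
representation from the character.

\begin{proposition}\label{local}
Let $(\chi,X)$ be regular, and let $\pi$ be generic with character $\cF(\chi)$.
Let $t\to\infty$. Fix a small $\rho_0$, a constant $c$, and a compact set
$\Omega\subset T$. There are a fixed $\rho\le\rho_0$ and an injection
$i:S^{\Lambda(\rho)}\to\pi$ such that
\[
\pi(\exp z)\,i(\xi)=\psi_X(z)\,i(h(z_V)\xi),\qquad
\pi(\tau)\,i(\xi)=\chi(\tau)\,i(\omega(\tau)\xi)
\]
for $\xi\in S^{\Lambda(\rho_0)}$, $|z|_t\le c$ and $\tau\in\Omega F^*$. Given a
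balanced covector, we may arrange that $\lambda\circ i=\mu_\ell$, where
$\lambda$ is a nonzero $\psi_N$-Whittaker functional and $\ell$ is the image of
$\fn$.
\end{proposition}

\begin{proof}
We are free to decrease $\rho_0$. Every compact subset of $T$ lies in the
product of two compact subsets of $T^{\reg}$, and $F^*$ is compactly generated
and acts by scalars. So it suffices to treat $\tau\in\Omega$ with
$\Omega\subset T^{\reg}$.

Put $\Lambda_0=\Lambda(\rho_0)$. Choose $\rho$ so small that
$\Lambda=\Lambda(\rho)$ lies in $\Ad(\tau)\Lambda_0$ for all $\tau\in\Omega$,
and $\Lambda^\perp\supset\Lambda(c)$. Apply Lemma \ref{heis} with this $\rho$,
with a constant $c_1$ exceeding the one in Lemma \ref{mirabolic}, and with a
large fixed $t_1$. By (\ref{trace}), $U\neq0$.

If $y\in\fn$ and $y_V\in\Lambda(c_1)$, then $y_\ft=o(1)$. So $\lambda$ is
invariant under $\ell\cap\Lambda(c_1)$ on $\widetilde H$. By Lemma \ref{lagr},
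it equals $\mu_\ell\otimes\lambda_U$ there. Suppose $\lambda_U(u)=0$. By Lemma
\ref{mirabolic}(c), the Whittaker functions of $S^\Lambda\otimes u$ vanish on
$\cP$, and so $u=0$. Hence $\dim U=1$ and $\lambda_U\ne0$. This defines $i$, and
proves the first formula and the last assertion.

Let $J_0=J(\rho_0,t_1\rho_0/\rho)$. It has the same intersection with $T$ as
$J(\rho,t_1)$, and its $\theta$-eigenspace is $i(S^{\Lambda_0})$. Since
$\tau J_0\tau^{-1}\supset J(\rho,t_1)$, the operator $\pi(\tau)$ maps this space
onto $i(S^{\Ad(\tau)\Lambda_0})$, compatibly with the Heisenberg actions. By
Schur's lemma, it acts there as $a(\tau)\omega(\tau)$ for a scalar $a(\tau)$.
Take the trace against the projector for $J_0$. Lemma \ref{weil}(a) and
(\ref{trace}) give $a(\tau)=\chi(\tau)$.
\end{proof}

\subsection{The computation}

Let $P,Q\in F[x]$ be monic of degree $n$, with roots $x_i$ and $y_j$. Let $X,Y$
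be their companion matrices, and put $E=F[X]$ and $K=F[Y]$. Put $A=E\otimes K$
and $Z=X\otimes1-1\otimes Y$.

\begin{definition}
The pair $(P,Q)$ is \emph{admissible} if the $Q(x_i)$ are distinct and nonzero,
and the $P(y_j)$ are distinct and nonzero. A sequence of admissible pairs is
\emph{good} if there are $r\to\infty$ and $\Delta>0$ such that all differences
between the $2n$ roots have absolute value at least $r$, and for all $i,j$
\[
|P'(x_i)|\asymp|Q'(y_j)|\asymp\Delta,\qquad |Q(x_i)|\asymp|P(y_j)|\asymp r\Delta .
\]
\end{definition}

For a given separable $P$, admissibility is a nonempty Zariski open condition on
$Q$. So it can be achieved by an arbitrarily small change of $Y$ inside $K$. We
make such changes without comment.

\begin{theorem}\label{RS}
There is a symmetric matrix $q(P,Q)$, whose entries are regular functions over
$\mathbb Q$ on the variety of admissible pairs, with the following property. Put
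\[
c(P,Q)=\lambda_{A/F}^{-1}\,\gamma_\psi(q(P,Q)).
\]
Let $(P,Q)$ be a good sequence, and let $\chi,\chi'$ be characters of $E^*,K^*$
with differentials $X,Y$. Let $\pi,\pi'$ be unitary generic representations
with characters $\cF(\chi),\cF(\chi')$. Then
\[
\gamma(\pi\times\pi'^\vee)\doteq
c(P,Q)\;\epsilon\big(\Ind\chi\otimes\Ind\chi'^{-1}\big).
\]
Moreover $c(P,Q)^8=1$, and $c(P,Q)$ does not change if all the roots are
multiplied by a square in $F^*$.
\end{theorem}

\begin{proof}
Let $e,f_0,N$ be as in (\ref{FE}). The matrices $X,Y$ differ only in the last
column:
\[
X-Y=fe,\qquad f=Q(X)f_0=-P(Y)f_0,\qquad ef=\tr X-\tr Y .
\]
Identify $F^n$ with $E$, and with $K$, through the cyclic vector $f_0$. Then $e$
and $f$ are balanced for both, and $\|e\|\,\|f\|\asymp r$. Put $t=r^{1/2}$.
Objects attached to $Y$ carry a prime.

\medskip\noindent
\emph{Step 1: the two norms $|\cdot|_t$ on $\g$ are equivalent.}
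By Lagrange interpolation, the change of coordinates has entries
$P(y_j)/((y_j-x_i)P'(x_i))$. These entries, and those of the inverse matrix, are
$\ll r/|x_i-y_j|\le(r/|x_i-y_j|)^{1/2}$. So if $|z|_t\le1$ for $X$, the
$(j,k)$ entry of $z$ for $Y$ is
\[
\ll\max_{i,l}\ r\,\big(|y_j-x_i|\cdot\max(r,|x_i-x_l|)\cdot|x_l-y_k|\big)^{-1/2}.
\]
Each of the three factors is at least $r$, and one is at least
$\max(r,|y_j-y_k|)$. So the entry is $\ll\max(r,|y_j-y_k|)^{-1/2}$. The converse
is symmetric.

\medskip\noindent
\emph{Step 2: linearization.}
Let $V''$ be the space of pairs $(b,v)$ of a row and a column vector, with
symplectic form $b'v-bv'$ and norm $t\max(\|b\|/\|e\|,\|v\|/\|f\|)$. Its
Heisenberg representation $S''$ acts on Schwartz functions of a row vector by
\[
h(b,v)\phi(a)=\psi(-av-\tfrac12bv)\,\phi(a+b).
\]
Put $\Phi_\phi(e+a)=\psi(-af)\phi(a)$. Suppose that $\phi$ is invariant under a
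ball of fixed radius in $V''$, and that $|z|_t\ll1$. Then $\phi$ is supported on
$\|a\|\ll\|e\|/t$, and $\|z\|\ll1/t$. Expanding $(e+a)\exp z$ to second order
gives
\[
\Phi_\phi(\,\cdot\,\exp z)=\psi(-ezf)\,\Phi_{h(ez,zf)\phi}.
\]
Let $\cW=V\oplus V'\oplus V''$, with the form on $V'$ negated. Its Heisenberg
representation is $S\otimes\overline{S'}\otimes S''$. Embed $\g$ in $\cW$ by
$z\mapsto(z_V,z_{V'},(ez,zf))$. This map is injective because $f$ is cyclic. Its
image is isotropic because $X-Y-fe=0$, and hence Lagrangian by dimension.

Apply Proposition \ref{local} to $\pi$ and $\pi'$, and use
$\phi\mapsto\Phi_\phi$. This embeds the vectors of
$S\otimes\overline{S'}\otimes S''$ invariant under a ball of fixed radius into
$\pi\otimes\overline{\pi'}\otimes C_c^\infty$. By Step 1, for $|z|_t\ll1$ the
element $\exp z$ acts on them as $h(z)$. The scalars
$\psi_X(z)\psi_Y(-z)\psi(-ezf)$ cancel. Fix a small ball, and let $\xi$ be a
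pure tensor invariant under it. All vectors that occur below are invariant under
a smaller ball of fixed radius, to which we apply Proposition \ref{local}.

\medskip\noindent
\emph{Step 3: the right side of (\ref{FE}).}
Let $\ell,\ell'$ be the images of $\fn$ in $V,V'$. The integrand at $g=1$ is
$\mu_1(\xi)$, where
\[
\mu_1=\mu_\ell\otimes\overline{\mu_{\ell'}}\otimes(\phi\mapsto\phi(0)).
\]
This functional is invariant under the Lagrangian
$\cL_1=\ell\oplus\ell'\oplus\{(0,v)\}$, and $\g\cap\cL_1=\fn$.

If $\Phi(eg)\ne0$, then $g\in\cP\exp z$ with $z\in\ft$ and $\|z\|\ll1/t$. So by
Lemma \ref{mirabolic}(c), the integrand is supported on $NJ(c,t)$ for a fixed
$c$. The integral is therefore a positive multiple of
$\int_{\fj(c,t)}\mu_1(h(z)\xi)\,dz$.

On the other hand, let $z\in\g$ satisfy $\mu_1(h(z)\xi)\ne0$. Then
$\|ez\|\ll\|e\|/t$, and by Lemma \ref{lagr}(a) we can write $z=y+z'$ with
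$y\in\fn$ and $|z'_V|_t\ll1$. Since $ez'=ez$, also $\|z'_\ft\|\ll1/t$. So
$z\in\fn+\fj(c,t)$, if $c$ is large enough. Hence the integral on the right of
(\ref{FE}) is a positive multiple of $(I_{\g,\cL_1}\mu_1)(\xi)$. By Lemma
\ref{lagr}, we can choose $\xi$ so that this is nonzero.

\medskip\noindent
\emph{Step 4: the left side of (\ref{FE}).}
Put $\tau=Q(X)^{-1}$ and $\tau'=-P(Y)^{-1}$, so that $\tau f=\tau'f=f_0$. These
elements are regular, and bounded modulo $F^*$.

The element $\tau\tau'^{-1}$ sends the basis vector $Y^{k-1}f_0$ to
$(\tau Y\tau^{-1})^{k-1}f_0$, and $\tau Y\tau^{-1}=X-f_0\,e\tau^{-1}$. By
induction on $k$, it lies in $N$, and all its entries just above the diagonal
equal $-e\tau^{-1}f_0=-ef$. Also
$\widehat{\Phi_\phi}(f)=\psi(ef)\int\phi$.

Substitute $\tau g$ for $g$. Absorb the factor $\omega_{\pi'}(-1)^{n-1}$ by
replacing $\tau'$ with $\tau''=((-1)^nP(Y))^{-1}$. The integrand at $g=1$
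becomes a positive multiple of
\[
\chi(\tau)\,\chi'(\tau'')^{-1}\,\psi(n\,ef)\,\mu_2(\xi),\qquad
\mu_2=\mu_\ell\,\omega(\tau)\otimes\overline{\mu_{\ell'}\,\omega'(\tau'')}
\otimes\Big(\phi\mapsto\int\phi\Big).
\]
The functional $\mu_2$ is invariant under
$\cL_2=\Ad(\tau)^{-1}\ell\oplus\Ad(\tau'')^{-1}\ell'\oplus\{(b,0)\}$. The group
$\tau^{-1}N\tau$ is attached to the flag spanned by $f,Xf,\dots$. So the
argument of Step 3 applies, with the transposed form of Lemma \ref{mirabolic}.
It replaces $\mu_2(\xi)$ by $(I_{\g,\cL_2}\mu_2)(\xi)$ after integration.

\medskip\noindent
\emph{Step 5: comparison.}
By Lemmas \ref{weil}(c) and \ref{lagr}(b),
$I_{\g,\cL_2}\mu_2\doteq\gamma_\psi(q_1)\,I_{\g,\cL_1}\mu_1$. Here $q_1$ is the
orthogonal sum of
\[
q_{X,\tau},\quad\beta_\tau|_\ell,\quad-q_{Y,\tau''},\quad
-\beta'_{\tau''}|_{\ell'},\quad m(\cL_1,\cL_2,\g).
\]
Therefore
\[
\gamma(\pi\times\pi'^\vee)\doteq
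\chi(Q(X))^{-1}\,\chi'((-1)^nP(Y))\,\psi(n\tr X-n\tr Y)\,\gamma_\psi(q_1).
\]
Now $\Ind\chi\otimes\Ind\chi'^{-1}$ is induced from the character
$(\chi\circ\Nm_{A/E})(\chi'\circ\Nm_{A/K})^{-1}$ of $A^*$, whose differential is
$Z$. We have $\Nm_{A/E}Z=Q(X)$ and $\Nm_{A/K}Z=(-1)^nP(Y)$. By Lemma
\ref{gauss}, its $\epsilon$-factor is the same expression, with
$\gamma_\psi(q_1)$ replaced by $\lambda_{A/F}\gamma_\psi(\frac12\tr Zy^2)$. So we
take $q=q_1\oplus(-\frac12\tr Zy^2)$.

Identify $V$ and $V'$ with $\fp$, and use the standard bases of
$\fp,\fn,\g,F^n$ and the monomial basis of $A$. Then all these forms have
entries regular on the admissible locus. If the roots are multiplied by $u$,
then up to isomorphism the form on $\cW$ is multiplied by $u$, the Lagrangians
are unchanged, and $\tau,\tau''$ are multiplied by $u^{-n}$. So each summand of
$q$ is multiplied by a power of $u$. This gives the last assertion.
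\end{proof}

\section{The local Langlands correspondence}

We prove Theorem \ref{main1} by induction on $n$, for all $p$-adic fields at
once. Assume it in degrees less than $n$.

\begin{lemma}\label{split}
Theorem \ref{main1} holds in degree $n$ if $E$ is not a field.
\end{lemma}

\begin{proof}
The representation $\pi(\Ind\chi)$ is parabolically induced from the
representations attached to the factors of $E$. Pairs $\{i,j\}$ taken from
different factors are not symmetric. So by (\ref{signs}),
$\gamma_\psi(q_{X,\tau})$ is the product of the corresponding indices for the
factors. The result follows from van Dijk's formula for induced characters
\cite{vD}.
\end{proof}

\subsection{Setup}

Let $E$ be a field and $(\chi,X)$ a regular sequence. Let $\pi$ be a sequence of
unitary supercuspidal representations with character $\cF(\chi)$, as in Section
\ref{existence}. Let $\varphi$ be its parameter. We must show that
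$\varphi=\Ind\chi$.

Suppose that $(P,Q)$ is good, where $P$ is the minimal polynomial of $X$ and $Q$
is reducible. By Lemma \ref{split}, we may take $\pi'=\pi(\Ind\chi')$ in Theorem
\ref{RS}. Thus
\begin{equation}\label{key}
\gamma\big(\varphi\otimes\Ind\chi'^{-1}\big)\doteq
c(P,Q)\;\epsilon\big(\Ind\chi\otimes\Ind\chi'^{-1}\big)
\end{equation}
for every $\chi'$ with differential $Y$.

We now produce enough such $Q$. Choose $u\in F^*$ with $|u|\asymp\gap(X)$. Along
a subsequence, each $|x_i-x_j|/|u|$ is either bounded or tends to infinity.
Boundedness is a Galois invariant equivalence relation on the embeddings of $E$.
It therefore corresponds to a subfield $E_1$, with $m=[E:E_1]\ge2$. Put
$X_1=m^{-1}\tr_{E/E_1}X$. Along a further subsequence,
\[
X=X_1+u\,(X^0+o(1)),
\]
where $X^0$ generates $E$ over $E_1$. The conjugates of $X_1/u$ move infinitely
far apart.

Let $R\in E_1[y]$ be monic, separable and reducible of degree $m$. Put
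$K=E_1[y]/(R)$ and $Y=X_1+uy$, and let $Q$ be the characteristic polynomial of
$Y$ over $F$. Let $P_1$ be the minimal polynomial of $X_1\in E_1$. Then $(P,Q)$
is good, with $r\asymp|u|$ and $\Delta=r^{m-1}|P_1'(X_1)|^m$. It stays good if
$Y$ is changed by $o(r)$. Moreover
\begin{equation}\label{QX}
Q(X)=u^m\,P_1'(X_1)^m\,R(X^0)\,(1+o(1)).
\end{equation}

\begin{lemma}\label{generate}
Modulo any open subgroup, $E^*$ is generated by finitely many of the quotients
$R(X^0)/\widetilde R(X^0)$, with $R,\widetilde R$ as above.
\end{lemma}

\begin{proof}
The quotient of $E^*$ by an open subgroup is finitely generated. So it suffices
to show that a character $\delta$ which is constant on the elements $R(X^0)$ is
trivial. Take $R$ split with large roots. Then $\delta(R(X^0))=\delta(R(0))$,
and $R(0)$ can be any large element of $E_1^*$. So $\delta$ is trivial on
$E_1^*$. Now take $R=(y-a)R_1$ with $a$ fixed. We find that $\delta$ is constant
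on the elements of the sets $E_1^*R_1(X^0)$, and these are dense in $E^*$.
\end{proof}

\subsection{On whether the parameter comes from the same Cartan}

\begin{proposition}\label{match}
Along a subsequence, $\varphi=\Ind(\chi\delta)$ for a fixed character $\delta$
with $\delta^8=1$. For every good sequence $(P,Q)$ with $Q$ reducible,
\begin{equation}\label{delta}
\delta(Q(X))=c(P,Q)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Write $\varphi=\Ind_{W_{E''}}^{W_F}(\varphi_0\otimes\chi'')$ as in Lemma
\ref{jordan}. Let $P''$ be the characteristic polynomial of the differential
$X''$ of $\chi''$, raised to the power $\dim\varphi_0$. It has degree $n$.

\medskip\noindent
\emph{Step 1: $X''$ is close to $X$.}
Fix an embedding of $E_1$ in $\overline F$. We may assume that the numbers
$(x-X_1)/u$, for $x$ a root of $P''$, converge in $\overline F\cup\{\infty\}$.
Let $\mathcal B$ be the multiset of finite limits. Take $R=\prod(y-b_j)$, with
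distinct $b_j\in E_1$ outside $\mathcal B$. Then $K=E_1^m$, and $Y$ has
components $Y_j=X_1+ub_j$. All differences between a root of $P''$ and a root of
$Q$ tend to infinity.

Twist $\chi'$ by a character $\nu$ of the first factor of $K^*$, of bounded
conductor. By Lemma \ref{gauss}, the two sides of (\ref{key}) are multiplied by
$\nu((-1)^nP''(Y_1))$ and by $\nu((-1)^nP(Y_1))$. This holds for every such
sequence $\nu$, so $P''(Y_1)/P(Y_1)\to1$.

Let $P^0$ be the minimal polynomial of $X^0$ over $E_1$. Up to a factor
independent of $b_1$, the ratio $P''(Y_1)/P(Y_1)$ is
\[
(1+o(1))\,P^0(b_1)^{-1}\prod_{b\in\mathcal B}(b_1-b).
\]
Since $b_1$ can take infinitely many values, $\mathcal B$ is the set of roots of
$P^0$, each with multiplicity one. By Galois conjugation, each $x_i$ is within
$o(r)$ of exactly one root of $P''$, and that root is simple. This gives a
Galois equivariant bijection between the roots of $P$ and of $P''$. Hence
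$\dim\varphi_0=1$ and $E''\cong E$. So $\varphi=\Ind(\chi\delta)$, where $\delta$
has a differential $X'=o(r)$.

\medskip\noindent
\emph{Step 2: $X'$ is bounded.}
Suppose that $\|X'\|\to\infty$. Let $\nu$ be a character of $K^*$ with
differential $Y'$, where $\|Y'\|\ll r/\|X'\|$. Pull back all characters to $A^*$
by the norm maps, and put $\Theta=\chi\chi'^{-1}$. For a character $\Xi$ with
differential $Z_\Xi$, put $\eta(\Xi)=\Xi(Z_\Xi)^{-1}\psi(\tr Z_\Xi)$. Apply
(\ref{key}) to $\chi'$ and to $\chi'\nu$. By Lemma \ref{gauss},
\[
\frac{\eta(\Theta\delta\nu^{-1})\,\eta(\Theta)}
{\eta(\Theta\delta)\,\eta(\Theta\nu^{-1})}
\]
is an eighth root of unity. Put $a=X'/Z$ and $b=-Y'/Z$. Both are $o(1)$, and
$Zab=O(1)$. The quotient equals
\[
\Theta\Big(\frac{1+a+b}{(1+a)(1+b)}\Big)^{-1}
\delta\Big(\frac{1+a+b}{1+a}\Big)^{-1}
\nu\Big(\frac{1+a+b}{1+b}\Big)
=\psi(-\tr Zab)=\psi\Big(\sum_{i,j}\frac{X'_iY'_j}{x_i-y_j}\Big).
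\]
The matrix $(u/(x_i-y_j))$ converges to a block diagonal matrix whose blocks are
Cauchy matrices. The limit is invertible. So we can choose $Y'$, of the allowed
size, for which the last sum is any fixed element of $F$. This is a
contradiction.

\medskip\noindent
\emph{Step 3.}
Thus $\delta$ has bounded conductor, and $\chi\delta$ has differential $X$. Now
(\ref{key}) and Lemma \ref{gauss} give (\ref{delta}). By (\ref{QX}) and Lemma
\ref{generate}, $\delta^8=1$. There are only finitely many such characters.
\end{proof}

\subsection{Calculation of the constant $c(P,Q)$}

\begin{proposition}\label{one}
If $(P,Q)$ is admissible and $Q$ is reducible, then $c(P,Q)=1$.
\end{proposition}

\begin{proof}
\emph{Step 1: passage to a number field.}
Write $Q=Q_1Q_2$, and let $\mathcal Z$ be the Zariski closure over $\mathbb Q$
of the point given by the coefficients of $P,Q_1,Q_2$. This point is generic in
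$\mathcal Z$. So $\mathcal Z$ is smooth there, and $q$ has constant rank nearby.
Hence $c$ is constant on a neighbourhood of the point in $\mathcal Z(F)$. By the
implicit function theorem, this neighbourhood contains algebraic points.

We may therefore assume that $P,Q_1,Q_2$ are defined over a totally imaginary
number field $k$ which is dense in $F$. After scaling $\psi$ by a square, it is
a local component of a character of $\mathbb A_k/k$. It suffices to show that
$c_v(P,Q)=1$ at every finite place $v$, for every reducible $Q\in k_v[x]$ such
that $(P,Q)$ is admissible. Put $\mathbb E=k[x]/(P)$, and let $X$ now denote the
class of $x$.

\medskip\noindent
\emph{Step 2: local characters.}
Let $u\to\infty$ through eighth powers in $k_v^*$. Multiplying all roots by $u$
turns $(P,Q)$ into a good sequence with the same constant $c_v(P,Q)$. If
$\mathbb E_v$ is a field, let $\delta_v$ be the character given by Proposition
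\ref{match} for a sequence with differential $uX$. Otherwise put $\delta_v=1$.
In both cases
\begin{equation}\label{dv}
\delta_v(Q(X))=c_v(P,Q)^{-1}
\end{equation}
for all reducible admissible $Q$ over $k_v$. In the first case this is
(\ref{delta}), since $\delta_v(u)=1$. In the second it follows from Lemma
\ref{split} and Theorem \ref{RS}. So we must show that every $\delta_v$ is
trivial, and we may assume that $\mathbb E$ is a field.

We also need $\delta_v$ on $k_v^*$. By Proposition \ref{local}, a generic
representation with character $\cF(\chi)$ has central character
$\chi(z)\omega(z)$, where
\[
\omega(z)=\gamma_{\psi_v}(z\,q_{X,X'})/\gamma_{\psi_v}(q_{X,X'})
\]
for any fixed regular $X'\in\mathbb E^*$. This is the Hilbert symbol of $z$ with
the signed discriminant of $q_{X,X'}$. On the other hand,
$\det\Ind(\chi\delta_v)$ is $\chi\delta_v$ times the Hilbert symbol with the
discriminant of $\mathbb E$. So there is a $d\in k^*$ such that
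\begin{equation}\label{centre}
\delta_v(z)=(z,d)_v\qquad\text{for all $v$ and all $z\in k_v^*$.}
\end{equation}

\medskip\noindent
\emph{Step 3: the $\delta_v$ form a Hecke character.}
Fix a sufficiently general $a\in k$. Take $Q=(x-a)R$, with $R$ monic of degree
$n-1$, and diagonalize $q(P,Q)$ over the function field of the space of $R$. We
obtain a nonzero polynomial $G_0(R)$ over $k$ with the following property. Where
$G_0\neq0$, the pair is admissible, and $q$ is equivalent to a diagonal form
whose nonzero entries are regular and invertible there.

For almost all $v$, if $R$ is integral at $v$ and $G_0(R)$ is a unit, then these
entries are units and $A_v$ is unramified. Thus $c_v(P,Q)=1$. By (\ref{dv}) and
(\ref{centre}), $\delta_v$ is constant on the units $zR(X)$, for such $R$ and
$z\in\mathfrak o_v^*$. These form a proportion $1-O(\Nm(v)^{-1})$ of the units of
$\mathbb E_v$. A character of a compact group that is constant on more than half
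of it is trivial. So $\delta_v$ is unramified for almost all $v$, and
$\delta=\prod_v\delta_v$ is a character of the id\`eles of $\mathbb E$.

Let $R\in k[x]$ with $G_0(R)\ne0$. The product formulas for the Weil index
\cite{Weil} and for $\lambda_{A/k}$ give $\prod_vc_v(P,Q)=1$; the complex places
contribute $1$. By (\ref{dv}), (\ref{centre}) and Hilbert reciprocity,
$\delta(zR(X))=\delta(X-a)^{-1}$ for all $z\in k^*$. So $\delta$ is constant on a
nonempty Zariski open subset of $\mathbb E^*$. Any two translates of that subset
meet, so $\delta$ is trivial on $\mathbb E^*$. Thus $\delta$ is a Hecke character
of finite order.

\medskip\noindent
\emph{Step 4.}
If a prime of $\mathbb E$ has local degree one over $v$, then $\mathbb E_v$ is
not a field, and so $\delta_v=1$. These primes have density one. By class field
theory and Chebotarev's theorem, $\delta=1$.
\end{proof}

\subsection{Proof of the main results}

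\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{split}, we may assume that $E$ is a field. By Propositions
\ref{match} and \ref{one}, $\varphi=\Ind(\chi\delta)$, and $\delta(Q(X))=1$ for
each of the polynomials $Q$ in (\ref{QX}). Lemma \ref{generate} gives
$\delta=1$. So $\pi(\Ind\chi)=\pi$ has character $\cF(\chi)$ along a subsequence
of any regular sequence. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{main1}, $\pi(\Ind\chi)$ has character $\cF(\chi)$ on $\Omega$.
By Proposition \ref{unique}, every irreducible representation with this property
is isomorphic to $\cInd\sigma_\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
Otherwise there is a sequence of irreducible unitary parameters, no two of which
are twists of each other, and none of which is covered by Theorem \ref{main2}.
Apply Lemma \ref{jordan}. If $E''=F$, the sequence contains only finitely many
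parameters up to twist. So $[E'':F]=n$, and the parameters are induced from a
regular sequence of characters. This is a contradiction.
\end{proof}

\section{Appendix}

We collect three lemmas used above. The first is standard; see
\cite{LV,Rao}.

\begin{lemma}\label{lagr}
Let $(h,S)$ be the smooth Heisenberg representation of a symplectic space over
$F$. For each Lagrangian $\ell$, the $\ell$-invariant functionals on $S$ form a
line. Let $\mu_\ell$ be a nonzero element of it.
\begin{enumerate}
\item[(a)] Let $\Lambda$ be a lattice with
$\psi(\frac12\langle\Lambda,\Lambda\rangle)=1$. The restriction of $\mu_\ell$ to
$S^\Lambda$ is nonzero, and spans the $(\ell\cap\Lambda^\perp)$-invariant
functionals there. If $\xi\in S^\Lambda$, then $\mu_\ell(h(y)\xi)=0$ unless
$y\in\ell+\Lambda^\perp$.
\item[(b)] The functional
$I_{\ell',\ell}\,\mu_\ell=\int_{\ell'/(\ell\cap\ell')}\mu_\ell\circ h(y)\,dy$ is
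nonzero and $\ell'$-invariant, and
\[
I_{\ell_3,\ell_2}I_{\ell_2,\ell_1}\,\mu_{\ell_1}\doteq
\gamma_\psi\big(m(\ell_1,\ell_2,\ell_3)\big)\,I_{\ell_3,\ell_1}\,\mu_{\ell_1}.
\]
Here $m(\ell_1,\ell_2,\ell_3)$ is a universal rational multiple of Kashiwara's
form
$\langle y_1,y_2\rangle+\langle y_2,y_3\rangle+\langle y_3,y_1\rangle$ on
$\ell_1\oplus\ell_2\oplus\ell_3$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{gersh}
Let $Y=\operatorname{diag}(y_i)$ and $Z$ be matrices over $\overline F$, with
$|Z_{ij}|\le C\max(1,|y_i-y_j|)^{1/2}$ and $C\ge1$. The eigenvalues of $Y+Z$ can
be ordered so that the $i$-th is within $C^2$ of $y_i$.
\end{lemma}

\begin{proof}
Suppose that $|x-y_i|>C^2$ for all $i$. By the ultrametric inequality, all
entries of $(x-Y)^{-1/2}Z(x-Y)^{-1/2}$ have absolute value less than $1$. So
$|\det(x-Y-Z)|=|\det(x-Y)|$. Comparing Newton polygons just outside each closed
disc of radius $C^2$ about a point $y_i$, we see that the two polynomials have
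the same number of roots in that disc.
\end{proof}

\begin{lemma}\label{jordan}
Let $\varphi$ be a sequence of irreducible unitary $n$-dimensional
representations of $W_F$. Along a subsequence,
$\varphi=\Ind_{W_{E''}}^{W_F}(\varphi_0\otimes\chi'')$, where $E''$ is a fixed
field, $\varphi_0$ is trivial on a fixed open subgroup of inertia, and the
differences between conjugates of the differential $X''$ of $\chi''$ tend to
infinity.
\end{lemma}

\begin{proof}
Up to an unramified twist, $\varphi$ has finite image. By Jordan's theorem, that
image has an abelian subgroup of index bounded in terms of $n$. Since $F$ has
finitely many extensions of each degree, there is a fixed finite Galois
extension $L/F$ such that $\varphi|_{W_L}$ is a sum of characters. Let
$\vartheta$ be one of them, with differential $x\in L$.

Along a subsequence, for each $s\in\operatorname{Gal}(L/F)$ the difference
$sx-x$ is either bounded or tends to infinity. The $s$ of the first kind form a
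subgroup $\Gamma$. Let $E''=L^\Gamma$, let $X''$ be the average of $x$ over
$\Gamma$, and let $\chi''$ have differential $X''$. The stabilizer of
$\vartheta$ lies in $\Gamma$. So by Clifford theory, $\varphi$ is induced from a
representation $\varphi_0\otimes\chi''$ of $W_{E''}$, whose restriction to $W_L$
involves only the $\Gamma$-conjugates of $\vartheta$. These have differential
$X''+O(1)$. Hence $\varphi_0|_{W_L}$ is a sum of characters of bounded
conductor.
\end{proof}

\end{document}
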